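\documentclass[12pt]{amsart}
\usepackage[text={15.5cm,23cm},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\sB}{\mathsf B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
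\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Nonlinear boundary layers to all orders]{Nonlinear boundary layers to all orders in periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a complete asymptotic expansion for the Dirichlet problem for nonlinear uniformly elliptic equations with periodic coefficients in a uniformly convex domain. The data may be large and the boundary may be periodically rough. The classical two-scale form of the expansion is valid below the order $\varepsilon^{(d+1)/2}$, and this threshold is sharp. From there on, the expansion is in powers of $\varepsilon^{1/2}$ and $\log\varepsilon$, with coefficients which are almost periodic in $1/\varepsilon$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement of results}

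This paper describes, to all orders in the small parameter $\ep$, the solution of
\begin{equation}\label{e.pde}
\left\{\begin{aligned}
&-\nabla\cdot\ba\Big(\frac x\ep,\nabla u^\ep\Big)=f(x)&&\text{in }\Omega^\ep,\\
&u^\ep=g_0(x)+\ep g_1\Big(x,\frac x\ep\Big)&&\text{on }\partial\Omega^\ep .
\end{aligned}\right.
\end{equation}
The unknown takes values in $\R^L$. We fix a smooth, bounded, uniformly convex domain $\Omega\subseteq\R^d$, $d\ge2$, with inner unit normal $\nu$, and put
\[
\Omega^\ep:=\Omega\setminus\Big\{x'+\delta\nu(x')\,:\,x'\in\partial\Omega,\ 0<\delta\le\ep\gamma\Big(x',\frac{x'}\ep\Big)\Big\}.
\]
The function $\gamma\ge0$ describes a rough wall; the basic case is $\gamma=0$. With $\T^d=\R^d/\Z^d$, we assume that
\begin{equation}\label{e.smooth}
f,g_0\in C^\infty(\overline\Omega),\quad g_1\in C^\infty(\overline\Omega\times\T^d),\quad
\gamma\in C^\infty(\partial\Omega\times\T^d),\quad \ba\in C^\infty(\T^d\times\R^{d\times L}),
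\end{equation}
and that, for some $\lambda>0$ and all $y,\xi,\eta$,
\begin{equation}\label{e.ell}
D_\xi\ba(y,\xi)\eta\cdot\eta\ge\lambda|\eta|^2,\qquad |D_\xi\ba|\le\lambda^{-1},\qquad
|\ba|+|\nabla_y\ba|\le\lambda^{-1}(1+|\xi|).
\end{equation}
Solutions of nonlinear systems can be singular, so we work in the classical situations in which they are not:
\begin{equation}\label{e.cases}
L=1,\qquad\text{or}\qquad d=2,\qquad\text{or}\qquad \ba\text{ is affine in }\xi .
\end{equation}
As $\ep\to0$, $u^\ep$ converges to the solution $\bar u$ of the homogenized problem
\[
-\nabla\cdot\bar\ba(\nabla\bar u)=f\quad\text{in }\Omega,\qquad \bar u=g_0\quad\text{on }\partial\Omega .
\]

Homogenization theory began with the formal series $\bar u(x)+\sum_{i\ge1}\ep^iu_i(x,x/\ep)$, see \cite{BLP,BP}. On a torus this series can be justified to every order; for nonlinear equations this is due to Cherednichenko and Smyshlyaev \cite{CS}. In a domain, the term of order $\ep$ violates the Dirichlet condition, and none of the $u_i$ is determined until the resulting boundary layers are understood. Their construction is a problem which goes back to \cite{BLP}.

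For linear systems, the first boundary layer is now well understood. After the work on polygonal domains \cite{MV,AA,GVM1}, G\'erard-Varet and Masmoudi \cite{GVM2} proved that it has a limit in uniformly convex domains. Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} obtained the nearly optimal rate in $L^q$ for $d\ge4$, and Shen and Zhuge \cite{SZ1} did so for $d=2,3$. See also \cite{Z} for domains of finite type, \cite{SZ2} for the $W^{1,p}$ regularity of the limiting boundary datum, and \cite{Mo} for its computation. These results identify $u_1$. The obstacle to going further is the dense set of boundary points with rational normal. Near each of them the layer thickens from $\ep$ to $\ep^{1/2}$, and the estimates on the half-space problems degenerate.

Much less is available for nonlinear equations in divergence form. Rates of convergence to $\bar u$ are given in \cite{WXZ}, and Feldman and Zhang \cite{FZ} have studied the nonlinear half-space problem. In nondivergence form, Kim and Lee \cite{KL} construct approximations of high order, but their boundary correctors solve problems which still have oscillating coefficients. For rough walls, effective boundary conditions are usually derived for a roughness which is periodic in coordinates on the wall \cite{APV,NNM}, so that there are no resonances.

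Our main result is a complete expansion for \eqref{e.pde}. For each primitive vector $k\in\Z^d$, let $x_k$ be the point of $\partial\Omega$ at which $\nu=k/|k|$.

\begin{theorem}\label{t.main}
Assume \eqref{e.smooth}, \eqref{e.ell} and \eqref{e.cases}. There is a unique family of functions $u_{j,a}(x,y,\tau)$, $j,a\in\N$, almost periodic in $\tau\in\R$ in the sense of Bohr with values in $C^\infty(\Omega\times\T^d;\R^L)$, with only finitely many nonzero for each $j$, such that the following holds. For all $m,n\in\N$ and every compact $K\subseteq\Omega$, there is $C<\infty$ such that, for all small $\ep$,
\begin{equation}\label{e.main}
\sup_{x\in K}\bigg|(\ep\nabla)^n\bigg(u^\ep(x)-\sum_{j=0}^m\sum_a\ep^{\frac j2}(\log\ep)^a\,
u_{j,a}\Big(x,\frac x\ep,\frac1\ep\Big)\bigg)\bigg|\le C\ep^{\frac{m+1}2}|\log\ep|^C .
\end{equation}
The frequencies of $u_{j,a}$ in $\tau$ belong to the group generated by the numbers $2\pi k\cdot x_k$. Moreover, the terms with $j\le d$ reduce to a classical two-scale expansion: uniformly on $K$,
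\begin{equation}\label{e.classical}
u^\ep(x)=\bar u(x)+\sum_{1\le i\le d/2}\ep^iu_i\Big(x,\frac x\ep\Big)+O\Big(\ep^{\frac{d+1}2}|\log\ep|^C\Big).
\end{equation}
\end{theorem}

No smallness of the data and no variational structure are required. To our knowledge, the theorem is new even for the Laplacian in the rough domain $\Omega^\ep$.

\begin{remark}[Sharpness]
Let $\Omega$ be the unit ball, $\ba(y,\xi)=\xi$, $f=g_0=\gamma=0$ and $g_1=\cos(2\pi y_1)$. The mean value property gives
\[
u^\ep(0)=\ep\,\Gamma\Big(\frac d2\Big)\Big(\frac\ep\pi\Big)^{\frac d2-1}J_{\frac d2-1}\Big(\frac{2\pi}\ep\Big)
=c_d\,\ep^{\frac{d+1}2}\cos\Big(\frac{2\pi}\ep-\frac{(d-1)\pi}4\Big)+O\big(\ep^{\frac{d+3}2}\big)
\]
with $c_d>0$. Hence the exponent in \eqref{e.classical} is optimal, and neither the dependence on $\tau$ nor the half-integer powers can be omitted. We do not decide which of the logarithms are really present.
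\end{remark}

\begin{remark}[The oscillating Dirichlet problem]
If $\ba$ is linear and $f=g_0=\gamma=0$, then $u^\ep/\ep$ solves the problem studied in \cite{GVM2,AKMP}, and the theorem expands it to all orders. For nonlinear equations, the amplitude $\ep$ in \eqref{e.pde} is the one produced by the correctors. It changes the gradient by $O(1)$, so the boundary layer is not a small perturbation. Oscillations of amplitude one are a different problem \cite{FZ}, which we do not treat.
\end{remark}

The proof uses neither Diophantine conditions nor the expansion of the Poisson kernel on which \cite{AKMP} is based. We fix a large parameter $T$ and solve the half-space problems only up to a relative error $T^{-1/2}$. This can be done smoothly in the normal vector, provided that we leave uncorrected the Fourier modes whose tangential frequency is less than $1/T$. Apart from a small remainder, these modes are either constant or supported near finitely many well separated points $x_k$. They oscillate slowly along the boundary and can therefore be handed to the linearized homogenized operator, which turns them into resonant layers and into structures of size $\ep^{1/2}$ at the points $x_k$. The functions produced in this way form an algebra. This allows us to iterate in the nonlinear equation, gaining a power of $T$ at each step. The outcome, Proposition~\ref{p.approx}, is an approximation with error $T^{-N}$ which is valid up to the boundary.

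Each approximation has an expansion in $\ep$, and it remains to show that the coefficients converge as $T\to\infty$. Comparing two approximations is not enough, because the numbers $k\cdot x_k$ may almost satisfy integer relations. We deform the medium by $O(\ep)$, which makes the phases $k\cdot x_k/\ep$ independent of each other.

Several ingredients are borrowed. The lifting of the half-space problem to $\T^d\times\R_+$ is from \cite{GVM1,GVM2}. Our regularization of it is a smoothed version of the usual zeroth-order penalization, for which, as for flux correctors, see \cite{JKO}. A second, homogenized layer near rational normals appears in \cite{CK,FK,FZ}, and for constant coefficients the points $x_k$ are the stationary points of \cite{ASS}. Near these points we use the power-logarithmic solutions of Kondrat'ev \cite{Ko} and the method of compound expansions \cite{MNP}.

\subsection{Notations and basic definitions}\label{s.notation}

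We fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Near $\partial\Omega$ we write $x=x'+\delta\nu$, with $x'\in\partial\Omega$ and $\nu=\nu(x')$. For $q\in\R^d$ we set $q^\perp=q-(q\cdot\nu)\nu$. Hats denote Fourier coefficients on the torus.

We will use the following classical fact.
\begin{itemize}
\item[(R)] Let $\bb(Y,\xi)$ be a smooth field satisfying \eqref{e.ell} and \eqref{e.cases}, and let $U$ be a smooth domain. Let $w$ be a weak solution of $-\nabla\cdot\bb(Y,\nabla w)=\phi$ in $U\cap B(Y_0,2)$, with smooth $\phi$ and smooth Dirichlet data on $\partial U\cap B(Y_0,2)$. Then the $C^n$ norm of $\nabla w$ in $U\cap B(Y_0,1)$ is bounded in terms of its $L^2$ norm in $U\cap B(Y_0,2)$ and of finitely many derivatives of the data.
\end{itemize}
By Schauder theory, only a $C^{1,\alpha}$ estimate is needed. See \cite{LU,GG} for $L=1$. For $d=2$ it follows from difference quotients and Meyers' estimate, see \cite{St}.

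The corrector $\chi(\cdot,\xi)$ is the periodic, mean-zero solution of $\nabla_y\cdot\ba(y,\xi+\nabla_y\chi)=0$, and $\bar\ba(\xi)$ is the mean of this flux. By (R) and the implicit function theorem, $\chi$ and $\bar\ba$ are smooth. Since $\bar\ba$ satisfies \eqref{e.ell} with another constant, $\bar u\in C^\infty(\overline\Omega)$. Put
\[
\xi_0(x,y):=\nabla\bar u(x)+\nabla_y\chi(y,\nabla\bar u(x)),\qquad A(x,y):=D_\xi\ba(y,\xi_0(x,y)).
\]
For a periodic field $F$, the linear cell problem and the flux corrector give
\begin{equation}\label{e.cell}
A\nabla_y\varphi[F]+F=\mathsf m[F]+\nabla_y\cdot\Sigma[F],
\end{equation}
where $\varphi[F]$ and $\Sigma[F]$ are periodic, $\Sigma[F]$ is skew-symmetric and $\mathsf m[F]$ does not depend on $y$. These three linear operators depend smoothly on $x$. The homogenized linearized coefficient is defined by $\bar A(x)\xi=\mathsf m[A\xi]$, and is uniformly elliptic.

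Finally we remove the roughness. Let $y=x/\ep$, $\theta=x'/\ep$ and $t=\delta/\ep$. If $t_0$ is a large constant, then $X(x)=x+\ep\gamma(x',\theta)\zeta(t/t_0)\nu$ is a diffeomorphism from $\Omega$ to $\Omega^\ep$ which is the identity for $t\ge t_0$. Its Jacobian matrix $J$ and $J^{-1}$ are smooth functions of $(x',\theta,t,\ep)$. The function $u^\ep\circ X$, still denoted by $u^\ep$, solves an equation with flux $(\det J)J^{-1}\ba(X/\ep,J^{-T}\xi)$. Thus
\begin{equation}\label{e.flat}
-\nabla\cdot\ba^\ep(x,\nabla u^\ep)=f+f_1(x',\theta,t,\ep)\ \text{ in }\Omega,\qquad
u^\ep=g_0+\ep g(x',\theta,\ep)\ \text{ on }\partial\Omega,
\end{equation}
where
\[
\ba^\ep(x,\xi)=\ba(y,\xi)+\bc(x',\theta,t,\ep,\xi).
\]
Here $\bc,f_1,g$ are smooth up to $\ep=0$ and periodic in $\theta$, the functions $\bc$ and $f_1$ vanish for $t\ge t_0$, and $\ba+\bc$ satisfies \eqref{e.ell} and \eqref{e.cases} in the fast variables. We work with \eqref{e.flat} from now on.

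\subsection{Outline of the paper}

Section~\ref{s.calculus} introduces the algebra in which the construction takes place. The nonlinear half-space problem and its linearization are treated in Section~\ref{s.half}, and the resonant modes in Section~\ref{s.res}. The iteration is carried out in Section~\ref{s.iter}. In Section~\ref{s.limit} we let $T\to\infty$ and prove Theorem~\ref{t.main}.

\section{An algebra of multiscale amplitudes}\label{s.calculus}

In this section we define three kinds of terms and record how they are multiplied and differentiated. Let $T$ be large and $\ep\le T^{-4}$, and set
\[
\ell:=T^{-2},\qquad h:=\sqrt\ep/\ell\in(0,1],\qquad \cK=\cK_T:=\{k\in\Z^d\text{ primitive}:|k|\le T^{1/4}\}.
\]
The Gauss map of $\partial\Omega$ is a diffeomorphism. Hence the points $x_k$, $k\in\cK$, are $cT^{-1/2}$-separated, and $|k^\perp|$ is comparable to $|k||x'-x_k|$ near $x_k$. We fix $R(\Omega)\ge2$ such that, with $B_k:=B(x_k,R/T)$,
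\begin{equation}\label{e.R}
T|k^\perp|\le1\quad\Longrightarrow\quad x'\in\tfrac12B_k\cup\tfrac12B_{-k}.
\end{equation}
The balls $8B_k$, $k\in\cK$, are disjoint for large $T$.

For use in Section~\ref{s.limit}, we allow a small deformation of the medium. Given a large integer $M_0$, let $\Psi_T$ be the set of $\psi:\overline\Omega\to\R^d$ which are constant on each $2B_k$ and satisfy
\[
\|\psi\|_T:=\max_{i\le M_0}T^{3-i}\|\nabla^i\psi\|_{L^\infty}\le1 .
\]
For $\psi\in\Psi_T$, the fast variables are henceforth
\begin{equation}\label{e.fast}
y=\frac{x+\psi(x)}\ep,\qquad t=\frac\delta\ep,\qquad\theta=y-t\nu,\qquad
\vartheta_k=\frac{k\cdot(x_k+\psi(x_k))}\ep\in\T ,
\end{equation}
and $u^\ep_\psi$ denotes the solution of \eqref{e.flat} with these $y,\theta$. Near $x_k$ we also use the following, often without the index $k$:
\[
r_k=(|x'-x_k|^2+\ep)^{1/2},\qquad\mu_k=\sqrt\ep/r_k,\qquad\sigma_k=k\cdot\theta,\qquad s_k=r_kt .
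\]

We adopt three conventions.

\emph{Uniformity.} Amplitudes are families indexed by $T$, $\psi\in\Psi_T$ and $\vartheta\in\T^\cK$. In their construction $\vartheta$ is a free parameter. It receives the value \eqref{e.fast} when they are evaluated as functions on $\Omega$. A family is \emph{bounded} if it is uniformly bounded, uniformly Lipschitz in $\psi$ for $\|\cdot\|_T$, and continuous in $\vartheta$.

\emph{Smoothness.} A family is \emph{smooth} if its derivatives up to some order $M$ are bounded. Each statement below means that the conclusion holds for any prescribed $M$, provided that the hypothesis holds for a sufficiently large one. We only perform finitely many operations, so the values of $M$ and $M_0$ can be chosen at the end. Likewise, the degrees of logarithms may increase and the constant $c>0$ below may decrease from step to step. None of these depends on $T$, and \emph{the displayed powers of $T$ do not depend on them}.

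\emph{Negligible terms.} Two large numbers $\Lambda,N'$ are fixed in advance. A function is \emph{negligible} if it is $O(T^{-N'})$ in $L^\infty$ for $T^{-\Lambda}\le\ep\le T^{-4}$. Identities in $\Omega$ are understood modulo negligible functions, and equations also modulo divergences of negligible fields.

\begin{definition}\label{d.adm}
Let $X$ be $\overline\Omega$ or $\partial\Omega$ and let $E$ be a Banach space. Introduce polar coordinates in $\R^{d+1}$ by $\rho_k\omega_k=((x-x_k)/\ell,h)$. A function $F:X\times(0,1]\to E$ is \emph{admissible}, written $F\in\cA(X;E)$, if it is a sum of a bounded number of terms
\[
(\log h)^aF_0(x,h)\qquad\text{and}\qquad(\log h)^a\sum_{k\in\cK}(\log\rho_k)^{a'}F_k(\rho_k,\omega_k)
\]
with bounded $a,a'\in\N$. Here $F_0$ is smooth in $(x/\ell,h)$ up to $h=0$, and the $F_k$ are smooth on $[0,\infty)\times S^d$, uniformly in $k$, and vanish for $\rho_k\ge2$. Sums of terms of the first kind are called \emph{regular}.
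\end{definition}

The class is unchanged if $x-x_k$ is replaced by other smooth coordinates centered at $x_k$, since the ratio of the radii and the new angle are smooth functions of $(\rho_k,\omega_k)$. It is stable under bounded bilinear operations, and its elements are $O((1+|\log h|)^C)$. It is stable under $\sqrt\ep\,\nabla_x$, because in the variable $z=(x-x_k)/\ell$ this operator is $h\nabla_z=\omega_{d+1}\,\rho\nabla_z$. On $\partial\Omega\cap2B_k$ we have $r=\ell\rho$, and the functions
\[
Tr,\qquad \mu,\qquad \nabla r,\qquad k^\perp/(|k|r)
\]
are admissible.

\begin{definition}
We use the following classes of amplitudes.
\begin{itemize}
\item \emph{Interior amplitudes} $F(x,y)$ form $\cI:=\cA(\overline\Omega;C^M(\T^d))$.
\item \emph{Layer amplitudes} $F(x',\theta,t)$ form $\cL:=\cA(\partial\Omega;E)$, where $E$ has the norm $\|e^{ct/T}F\|_{H^M(\T^d\times\R_+)}$.
\item \emph{Resonant amplitudes} $\sum_{k\in\cK}F_k(x',y,\sigma_k,s_k)$ form $\cR$. Here $F_k=0$ for $x'\notin B_k$, and $|k|^MF_k$ is admissible on $\partial\Omega$, uniformly in $k$, for the norm $\|(1+s)^MF\|_{C^M(\T^d\times\T\times\R_+)}$.
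\item \emph{Boundary amplitudes} $b(x',\theta)$ form $\cB:=\cA(\partial\Omega;C^M(\T^d))$. Those with $\hat b(x',q)=0$ whenever $T|q^\perp|>1$ form $\cB_0$.
\end{itemize}
We set $\cM:=\cI+\cR+\cL$.
\end{definition}

When elements of $\cL$ and $\cR$ are evaluated on $\Omega$, they are multiplied by $\zeta(T\delta)$. Where this factor differs from $1$, we have $t/T\ge T^2/2$ and $s\ge T/2$. It therefore causes only negligible errors, and we omit it from the notation. Define
\[
D:=\nabla_\theta^\perp+\nu\partial_t,\qquad \cD:=\frac{k^\perp}r\partial_\sigma+\nu\partial_s .
\]

\begin{lemma}\label{l.calc}
\textup{(i)} We have $\cI\cdot\cI\subseteq\cI$, $(\cI+\cR)\cdot\cR\subseteq\cR$ and $\cM\cdot\cL\subseteq\cL$. The trace on $\partial\Omega$ of an element of $\cM$ belongs to $\cB$.

\textup{(ii)} The operator $\ep\nabla-\nabla_y$ maps $\cI$ to $T^{-1}\cI$ and $\cR$ to $r\cR\subseteq T^{-1}\cR$. The operator $\ep\nabla-D$ maps $\cL$ to $T^{-2}\cL$.

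\textup{(iii)} On amplitudes independent of $y$, $\frac\ep r\nabla-\cD$ maps $\mu^j\cR$ to $\mu^{j+1}\cR$.
\end{lemma}

\begin{proof}
To multiply two amplitudes, we express the first in the variables of the second, after cutting off interior factors to $\delta<2/T$. Let $(\rho',\omega')$ be the polar coordinates of $x'$. Since $\delta=r\mu^2s$,
\[
\rho\omega=\rho'\big(\omega'+\mu^2s\,(\nu,0)\big),\qquad x/\ell=x'/\ell+h\mu s\nu .
\]
The vector in parentheses has length between $c$ and $1+s$. Thus an interior amplitude is an admissible function of $x'$ whose derivatives grow at most polynomially in $s$. Similarly, the relations
\[
\delta/\ell=T^{-1}h^2\,(t/T),\qquad s=(Tr)(t/T),\qquad y=\theta+t\nu,\qquad\sigma=k\cdot\theta
\]
turn interior and resonant amplitudes into admissible functions of $x'$ whose derivatives in all variables grow at most polynomially in $t/T$. Here we use $|\ell\nabla_{x'}(t\nu)|\le Ct/T^2$. Polynomial growth is absorbed by the decay of the other factor, and powers of $|k|$ by the weight $|k|^M$. Resonant terms with different $k$ have disjoint supports. This proves (i).

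The differential of the projection onto $\partial\Omega$ is $\nabla x'=(I+\delta\Upsilon(x))(I-\nu\otimes\nu)$ with $\Upsilon$ smooth, and $\psi$ is constant on the support of each resonant term. Therefore
\begin{gather*}
\ep\nabla y=I+\nabla\psi,\qquad\ep\nabla\theta=\nabla x'+\nabla\psi,\qquad\ep\nabla t=\nu,\\
\ep\nabla\sigma=(I+\delta\Upsilon)k^\perp,\qquad\ep\nabla s=r\nu+\delta\nabla r .
\end{gather*}
We have $\nabla\psi\in T^{-2}\cI$ and $\delta=T^{-3}h^2(t/T)=r\mu^2s$. The derivative in the slow variable is $\ep\nabla_x=\sqrt\ep\,(\sqrt\ep\,\nabla_x)$, where $\sqrt\ep=T^{-2}h=r\mu$. Finally $\sqrt\ep\,\nabla\mu=-\mu^2\nabla r$. The chain rule now gives (ii) and (iii).
\end{proof}

\section{Half-space boundary layer problems}\label{s.half}

In this section $x'\in\partial\Omega$ is a parameter and the equations are posed for $(\theta,t)\in\T^d\times\R_+$. The functions $\xi_0$ and $A$ are evaluated at $(x',\theta+t\nu)$. We consider two problems, each given by a flux $\bb$, a source $G$ and a boundary datum $b$. The nonlinear problem is
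\begin{equation}\tag{N}
\begin{gathered}
\bb(\eta)=\ba(\theta+t\nu,\xi_0+\eta)+\bc(x',\theta,t,0,\xi_0+\eta)-\ba(\theta+t\nu,\xi_0),\\
G=0,\qquad b=g(x',\theta,0)-\chi(\theta,\nabla\bar u(x')).
\end{gathered}
\end{equation}
Let $V_0$ be the function which Proposition~\ref{p.half} below associates to (N), and write $D_\eta\bb(DV_0)=A+A_1$. Then $A_1\in\cL$. The linearized problem is
\begin{equation}\tag{L}
\bb(\eta)=(A+A_1)\eta+F,\qquad\text{with arbitrary } F,G\in\cL\text{ and } b\in\cB .
\end{equation}

\begin{proposition}\label{p.half}
In both cases there exist $V$ with $DV,\,T^{-1}V\in\cL$, and $F'\in\cL$, $b'\in\cB$, $\beta\in\cB_0$, such that
\begin{equation}\label{e.half}
D\cdot\big(\bb(DV)-T^{-\frac12}F'\big)+T^{-1}G=0,\qquad V|_{t=0}=b+T^{-\frac12}\big(b'+T\beta\big).
\end{equation}
In case \textup{(N)}, these functions are smooth in $x'/\ell$ and independent of $h,\psi,\vartheta$. In case \textup{(L)}, they are obtained from $(F,G,b)$ by linear operators with the same properties.
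\end{proposition}

\begin{proof}
We write $\|U\|:=\|e^{ct/T}U\|_{L^2(\T^d\times\R_+)}$ and $\en U:=\|DU\|+T^{-1}\|U\|$.

\emph{Step 1. The penalized problem.} Fix $\phi\in C_c^\infty(0,1)$ with integral $1$ and define
\[
\widehat{\Pi U}(q,t):=\zeta(T|q^\perp|)\int_0^1\phi(t')\,\hat U(q,t+Tt')\,dt' .
\]
The $L^2$ adjoint $\Pi^*$ involves the same multiplier, and a convolution at scale $T$ of the extension by zero. Hence
\begin{equation}\label{e.Pi}
\|U-\Pi U\|_{L^2}\le CT\|DU\|_{L^2},\qquad \|D^j\Pi^*\Pi U\|\le C_jT^{-j}\|U\| .
\end{equation}
Both operators commute with translations in $\theta$. Consider
\begin{equation}\label{e.pen}
-D\cdot\bb(DU)+T^{-2}\Pi^*\Pi U=T^{-1}G,\qquad U|_{t=0}=b .
\end{equation}
By the first inequality in \eqref{e.Pi}, the operator is strongly monotone and Lipschitz for the norm $\en\cdot$ with $c=0$, uniformly in $T$ and $\nu$. Thus \eqref{e.pen} has a unique solution.

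Suppose that $\bb(\eta)=\sB\eta+F$, with $\sB$ bounded, measurable and elliptic. Subtract $b\zeta(t)$ from $U$ and test with $w^2$ times the difference, where $w=e^{c\min(t,t_1)/T}$. We have $|Dw|\le cw/T$, and $w^{\pm1}\Pi w^{\mp1}-\Pi$ has norm $O(c)$ on $L^2$. For small $c$ the resulting terms can be absorbed. Letting $t_1\to\infty$, we get
\begin{equation}\label{e.energy}
\en U\le C\big(\|F\|+\|G\|+\|b\|_{H^1(\T^d)}\big).
\end{equation}

\emph{Step 2. Regularity in case \textup{(L)}.} Difference quotients and \eqref{e.energy} bound $\en{\partial_\theta^\alpha U}$ by induction on $|\alpha|$. Derivatives in $t$ are then bounded by solving the equation for $\partial_t^2U$ and using \eqref{e.Pi}. Next we apply $\ell\nabla_{x'}$ to \eqref{e.pen}. On the coefficients, it produces factors $O(1+t/T)$, which are absorbed by decreasing $c$. On $D$, it produces $T^{-2}$ times a first-order operator in $(\theta,t)$. On the multiplier $\zeta(T|q^\perp|)$, it produces a multiplier of size $O(|q|/T)$ with the same support. All the resulting terms are of the form $D\cdot F+T^{-1}G$ with $F,G$ already controlled, and the same holds for higher derivatives. Thus $(F,G,b)\mapsto(DU,T^{-1}U)$ is a bounded linear operator which is smooth in $x'/\ell$. In particular $DU,\,T^{-1}U\in\cL$.

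\emph{Step 3. Regularity in case \textup{(N)}.} We can write $\bb(DU)=\sB DU+\bb(0)$ with $\sB$ elliptic, and \eqref{e.ell} gives $|\nabla_\theta\bb(\eta)|\le C(|\eta|+\mathbf 1_{t\le t_0})$. So \eqref{e.energy}, applied to $U$ and its difference quotients, yields
\[
\en U+\en{\nabla_\theta U}\le C .
\]
For a function $Z$ on $\T^d\times\R_+$, put $Z^\theta(Y):=Z(\theta+Y^\perp,Y\cdot\nu)$ for $Y\cdot\nu>0$, so that $\nabla Z^\theta=(DZ)^\theta$. The trace inequality on discs of codimension one in $\T^d$ shows that, for every ball $B$ of radius $2$,
\begin{equation}\label{e.trace}
\int_{B\cap\{Y\cdot\nu>0\}}|Z^\theta|^2\le C\|Z\|\big(\|Z\|+\|\nabla_\theta Z\|\big).
\end{equation}
For almost every $\theta$, $U^\theta$ is a weak solution of a uniformly elliptic equation in a half-space, with right side $-(T^{-2}\Pi^*\Pi U)^\theta$. By \eqref{e.Pi} and \eqref{e.trace}, this right side is bounded with all its derivatives, and the local energy of $U^\theta$ is bounded. Hence (R) gives $|DU|+|D^2U|\le C$.

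Let $W$ be a difference quotient of $U$ in $\theta$. It solves \eqref{e.pen} with a flux $\sB\eta+F$, where $\sB^\theta$ and $F^\theta$ are uniformly bounded and Lipschitz. Moreover $|\nabla_\theta\sB|\le C+Z$ and $|\nabla_\theta F|\le Z$ for some $Z$ with $\|Z\|\le C$. Applying \eqref{e.energy} to $\nabla_\theta W$ gives the first of the inequalities
\[
\en{\nabla_\theta W}\le C\big(1+\|DW\|_{L^\infty}\big),\qquad
\|DW\|_{L^\infty}\le C\big(1+\en{\nabla_\theta W}^{1/2}\big).
\]
The second follows from the Schauder estimate for $W^\theta$, together with \eqref{e.Pi}, \eqref{e.trace} and $\en W\le C$. Both quantities are finite, so they are bounded independently of the step of the difference quotient. Therefore $|\nabla_\theta DU|\le C$ and $\en{\nabla_\theta^2U}\le C$.

Since $DU$ is now Lipschitz in $\theta$, Moser's inequalities on $\T^d$ give, for $|\alpha|=n+1$ and each $t$,
\[
\big\|\partial_\theta^\alpha(\bb(DU))-D_\eta\bb(DU)\,D\partial_\theta^\alpha U\big\|_{L^2(\T^d)}
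\le C\big(\|DU\|_{H^n(\T^d)}+\mathbf 1_{t\le t_0}\big).
\]
By induction, with a difference quotient for the last derivative, \eqref{e.energy} bounds all $\en{\partial_\theta^\alpha U}$. The equation then bounds the derivatives in $t$. Differences and derivatives in $x'$ solve linear problems with smooth coefficients and are estimated as in Step~2. Thus again $DU,\,T^{-1}U\in\cL$.

\emph{Step 4. Removal of the penalization.} Let $H:=T^{-2}\Pi^*\Pi U$, so that $TH\in\cL$. We look for a decaying solution of
\[
-D\cdot\bar A(x')Dv=H,
\]
with no boundary condition. In the variable $\tilde t=t/T$, the $q$-th Fourier coefficient must satisfy
\[
-(2\pi i\kappa+\nu\partial_{\tilde t})\cdot\bar A\,(2\pi i\kappa+\nu\partial_{\tilde t})\hat v=T^2\hat H,\qquad\kappa:=Tq^\perp,
\]
and $\hat H=0$ for $|\kappa|\ge1$. For $\kappa=0$ this operator is an isomorphism from $e^{-c\tilde t}H^2(\R_+)$ to $e^{-c\tilde t}L^2(\R_+)$, inverted by integrating from infinity. It remains one for $|\kappa|\le c_1$. For $|\kappa|\ge c_1/2$ its Dirichlet problem is coercive, also with a small exponential weight. A partition of unity in $\kappa$ yields a right inverse which is smooth in $\kappa,\nu,\bar A$. We obtain
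\[
T^{-1}v,\ Dv,\ TD^2v\in\cL,\qquad \hat v(q,\cdot)=0\ \text{ if }T|q^\perp|>1 .
\]
By the inequality $\sup_t\|Z(\cdot,t)\|^2_{L^2(\T^d)}\le2\|Z\|\|\partial_tZ\|$, the functions $T^{-1/2}v$ and $T^{1/2}Dv$ are admissible with values in $C^M(\T^d\times\R_+)$.

Set $w:=v+\varphi[ADv]$, where the cell operators act on the variable $y$ of $A$ and are then evaluated at $y=\theta+t\nu$. By \eqref{e.cell},
\[
ADw\in\bar ADv+D\cdot\Sigma[ADv]+T^{-1}\cL,
\]
and the middle term is annihilated by $D\cdot$. Furthermore
\[
\bb(DU+Dw)-\bb(DU)-ADw=\int_0^1\big(D_\eta\bb(DU+\varsigma Dw)-A\big)\,d\varsigma\;Dw\in T^{-\frac12}\cL,
\]
since the integral is in $\cL$ and $Dw$ is $O(T^{-1/2})$ in $C^M$. Thus $V:=U+w$ satisfies \eqref{e.half}, with $\beta=T^{-1/2}v|_{t=0}$ and $b'=T^{1/2}\varphi[ADv]|_{t=0}$.
\end{proof}

\section{Resonant layers near the rational points}\label{s.res}

We now correct the datum $\beta$ which was left over in \eqref{e.half}. The first lemma shows that the linearized homogenized problem preserves admissibility.

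\begin{lemma}\label{l.green}
Let $F\in\cA(\overline\Omega;\R^{d\times L})$ and $\beta\in\cA(\partial\Omega;\R^L)$. The solution of
\[
\nabla\cdot(\bar A\nabla v+F)=0\ \text{ in }\Omega,\qquad v=\sqrt\ep\,\beta\ \text{ on }\partial\Omega
\]
satisfies $v,\nabla v\in T^{1/8}\cA(\overline\Omega)$.
\end{lemma}

\begin{proof}
For $z\in\R^d$ with $z_d\ge0$, write $(z,h)=\rho\omega$. Call a function \emph{homogeneous of degree $j$} if it is a finite sum of terms $\rho^j(\log h)^a(\log\rho)^{a'}\Theta(\omega)$ with $\Theta$ smooth up to $h=0$. Let $L_0=-\nabla\cdot\sB\nabla$, where $\sB$ ranges over a compact set of constant elliptic tensors. In Steps 1 and 2 we show that, for $\phi,\phi'$ homogeneous of degrees $j-2$ and $j\ge1$, the problem
\begin{equation}\label{e.model}
L_0v=\phi\ \text{ in }\{z_d>0\},\qquad v=\phi'\ \text{ on }\{z_d=0\}
\end{equation}
has a solution which is homogeneous of degree $j$.

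\emph{Step 1. Data independent of $h$.} Following \cite{Ko}, consider on the hemisphere the operators
\[
\mathfrak A(p)U:=\big(|z|^{2-p}L_0(|z|^pU),\ U|_{z_d=0}\big),\qquad p\in\mathbb C .
\]
They are coercive for $\operatorname{Re}p=1-\frac d2$ and differ from each other by compact operators, so $\mathfrak A(p)^{-1}$ is meromorphic. A pole with $\operatorname{Re}p>1-\frac d2$ gives a solution $|z|^pU$ of the problem with zero data, and a multiple pole gives one containing $\log|z|$. Such solutions have finite energy near $0$, hence are smooth there. These poles are therefore simple and located at integers. By passing to the adjoint, so are all the others. For $n\in\Z$, the function
\[
\frac{a!}{2\pi i}\oint_{|p-n|=\frac12}\frac{|z|^p\,\mathfrak A(p)^{-1}(\Theta,\Theta')}{(p-n)^{a+1}}\,dp
\]
solves \eqref{e.model} away from $0$ with data $|z|^{n-2}(\log|z|)^a\Theta$ and $|z|^n(\log|z|)^a\Theta'$. It is $|z|^n$ times a polynomial in $\log|z|$ whose coefficients are smooth on the hemisphere, uniformly in $\sB$.

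\emph{Step 2. Homogeneous data.} Powers of $\log h$ are constants in \eqref{e.model}, so we may assume that there are none in the data. For $z\neq0$, expand $\phi,\phi'$ in powers of $h$ to a large order $n$. Let $v_i$ be the solution from Step~1, of degree $j-i$, whose data are the coefficients of $h^i$. Then
\[
v^{\rm out}:=\big(1-\zeta(|z|/h)\big)\sum_{i<n}h^iv_i(z)
\]
is homogeneous of degree $j$. By Taylor's formula, the errors which it leaves in \eqref{e.model} are sums of terms $h^{j-2}(\log h)^aS(z/h)$ and $h^j(\log h)^aS'(z/h)$, where $S$, $S'$ and their derivatives are $O((1+|Z|)^{j+1-n})$. We remove the boundary errors with the extension $S'(Z_1,\dots,Z_{d-1})\zeta(Z_d)$. For large $n$, its decay ensures that the corresponding term is homogeneous.

Let $\mathcal G$ be the Green matrix of $L_0$ in the half-space. It has degree $2-d$ under dilations, is smooth up to the boundary away from the diagonal, and vanishes when either argument is on the boundary. The remaining errors are removed by the terms $h^j(\log h)^aW(z/h)$, where
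\[
W(z/h)=h^{d-2}\int\mathcal G(z,hY)S(Y)\,dY .
\]
The function $W$ is smooth, and we must check that $W(z/h)$ is smooth up to $h=0$ for $\frac12\le|z|\le2$. Split the integral with the cutoff $\zeta(4h|Y|)$. The inner part can be differentiated under the integral sign, each derivative costing at most a factor $1+|Y|$. The outer part is the Green potential of $h^{-2}(1-\zeta(4|z|))S(z/h)$. This source decays at infinity and vanishes to high order at $h=0$ together with its derivatives, so elliptic regularity applies. This solves \eqref{e.model}. Since $\mathcal G(z,0)=0$, we also see that
\begin{equation}\label{e.tail}
h^jW(z/h)=O(h^{j+d-1})\qquad\text{for fixed }z\ne0 .
\end{equation}

\emph{Step 3. Conclusion.} Near $x_k$, take coordinates which flatten the boundary, divide them by $\ell$, and write $v=\ell\tilde v(z)$. The problem becomes
\[
\nabla\cdot(\sB(\ell z)\nabla\tilde v+\tilde F)=0,\qquad\tilde v|_{z_d=0}=h\beta .
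\]
Taylor expansion in $\rho$ decomposes $\tilde F$ and $h\beta$ into homogeneous terms, of degrees at least $0$ and $1$ respectively. The remainders vanish to high order at $\rho=0$ and are therefore regular. Expand $\sB(\ell z)$ as well and solve \eqref{e.model} successively in degrees $j=1,2,\dots,n$. Multiply the sum of the solutions by $\ell\zeta(\rho/2)$ and sum over $k$. This defines $v^{\rm sing}$, and both $v^{\rm sing}$ and $\nabla v^{\rm sing}$ are admissible.

For large $n$, the difference $v':=v-v^{\rm sing}$ has boundary datum $\ell\beta'$ and source $\nabla\cdot F'+\ell^{-1}\phi$. Here $\beta',F',\phi$ are regular, and $\phi$ is supported within $C\ell$ of the points $x_k$. Integrating $\phi$ in $z_d$ from infinity, we absorb it into $F'$. The global Schauder estimates give, for the coefficient of each power of $\log h$ and for its derivatives in $h$,
\[
\|v'\|_{C^{i+1,\alpha}(\overline\Omega)}\le C\ell^{-i-\alpha},\qquad i\ge0 .
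\]
With $\alpha=\frac1{16}$ we have $\ell^{-\alpha}=T^{1/8}$, so $T^{-1/8}v'$ and $T^{-1/8}\nabla v'$ are regular.
\end{proof}

\begin{proposition}\label{p.macro}
Let $F\in\cI+\cR$ and $\beta\in\cB_0$. There is $w$ with $w,\nabla w\in T^{1/8}(\cI+\cR)$ such that
\[
\nabla\cdot\big(A(x,y)\nabla w+F\big)\in T^{-\frac78}\,\nabla\cdot(\cI+\cR),\qquad
w|_{\partial\Omega}\in\ep\big(T\beta+T^{\frac18}\cB\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Splitting the datum.} The Fourier modes of $\beta$ which are not multiples of an element of $\cK$ have frequency larger than $T^{1/4}$. By smoothness in $\theta$, their sum is in $T^{-1}\cB$. By \eqref{e.R}, the remaining modes add up to
\[
\beta^\sharp=\beta_0(x')+\sum_{k\in\cK}\beta_k(x',\sigma_k),
\]
where $\beta_k$ is supported in $B_k$ and $|k|^M\beta_k$ is admissible. In Steps 2 and 3 we construct $v$, independent of $y$, with $v,\nabla v\in T^{1/8}(\cI+\cR)$ and
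\begin{equation}\label{e.v}
\nabla\cdot(\bar A\nabla v+\mathsf m[F])=0\ \text{ in }\Omega,\qquad v=\ep T\beta^\sharp\ \text{ on }\partial\Omega .
\end{equation}

\emph{Step 2. The resonant layers.} Suppose that we have to correct a flux $Q\in\mu^j\cR$ and attain a boundary value $\frac\ep rb$, where $b$ is the restriction to $s=0$ of an element of $\mu^j\cR$, and both are independent of $y$. Initially $j=0$, $Q$ is the resonant part of $\mathsf m[F]$, and $b=(Tr)\beta_k$.

Since $1-\zeta(2\mu)$ is divisible by $\mu$, we can multiply both data by $\zeta(2\mu)$ and leave the rest to stage $j+1$. On the support of $\zeta(2\mu)$ we have $|x'-x_k|\ge r/2$, so $c\le|k^\perp|/r\le C|k|$. We solve
\[
\cD\cdot\big(\bar A(x')\cD U+Q\big)=0\qquad\text{for }(\sigma,s)\in\T\times\R_+
\]
as follows. On the part with zero mean in $\sigma$ we impose the boundary value given by $b$. This problem is coercive by Poincar\'e's inequality in $\sigma$, also with weights $(s_0+s)^M$ for large $s_0$. Its solution depends smoothly on $k^\perp/r$, $\nu$ and $\bar A$, with bounds polynomial in $|k|$. The mean of $U$ is found by integration from $s=\infty$. Thus $U\in\mu^j\cR$, and $U|_{s=0}-b$ does not depend on $\sigma$.

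Let $P:=-\int_s^\infty(\bar A(x')\cD U+Q)$ and $\Sigma_{il}:=\nu_lP_i-\nu_iP_l$. Then $\cD\cdot P=0$, and so $\cD\cdot\Sigma=\bar A(x')\cD U+Q$. We have $\bar A(x)-\bar A(x')=O(r\mu^2s)$ and $\nabla(\ep/r)=-\mu^2\nabla r$. Hence Lemma~\ref{l.calc}(iii) gives
\[
\bar A\nabla\Big(\frac\ep rU\Big)+Q-\nabla\cdot\Big(\frac\ep r\Sigma\Big)\in\mu^{j+1}\cR .
\]
The third term is divergence free. We add $\frac\ep rU$ to $v$, set aside the boundary error which does not depend on $\sigma$, and pass to stage $j+1$. We stop after a large number $n$ of stages.

\emph{Step 3. The remainder is admissible.} We claim that, for large $n$, an element of $\mu^n\cR$ which is independent of $y$ belongs to $\cA(\overline\Omega)$ after the substitution
\[
\sigma=\vartheta_k+\frac{k\cdot(x'-x_k)}\ep .
\]
This is the only place where $\vartheta$ enters the construction. Use normal coordinates divided by $\ell$, so that $z=(z',z_d)$ with $z_d=\delta/\ell=h\mu s$. Let $(\rho,\omega)$ and $(\rho',\omega')$ be the polar coordinates of $x$ and $x'$. Then $\rho/h\le C(\mu^{-1}+s)$, and thus
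\begin{equation}\label{e.flatness}
\mu^n(1+s)^{-n}\le C(h/\rho)^n .
\end{equation}
As $k$ is normal to $\partial\Omega$ at $x_k$, we have
\[
\sigma-\vartheta_k=|k|\,\frac{z'\cdot\mathsf Q_k(\ell z')z'}{h^2},\qquad s=\frac{\rho'z_d}{h^2},\qquad \frac h\rho\le\frac{\rho'}\rho\le C,
\]
with a uniformly smooth matrix $\mathsf Q_k$. For $\rho\le2$, the derivatives of $\sigma$, $s$, $\omega'$, $\rho'$ and $\log(\rho'/\rho)$ with respect to $(\rho,\omega)$ are therefore bounded by powers of $|k|\rho/h$. For $\rho\ge1$, the same is true of their derivatives with respect to $(z,h)$. Up to any prescribed order, these powers are compensated by \eqref{e.flatness} and by the weight $|k|^M$. This proves the claim.

What remains to be corrected in \eqref{e.v} is now an admissible flux and a boundary datum in $\sqrt\ep\,\cA(\partial\Omega)$, because $\ep/r=\sqrt\ep\,\mu$ and $\ep T\beta_0=\sqrt\ep\,T^{-1}h\beta_0$. Lemma~\ref{l.green} completes the construction of $v$.

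\emph{Step 4. The corrector.} Put $F^*:=A\nabla v+F$ and $w:=v+\ep\varphi[F^*]$. By \eqref{e.cell} and Lemma~\ref{l.calc}(ii),
\[
A\nabla w+F\in\bar A\nabla v+\mathsf m[F]+\nabla\cdot\big(\ep\Sigma[F^*]\big)+T^{-\frac78}(\cI+\cR).
\]
Taking the divergence and using \eqref{e.v} gives the equation. On the boundary, $w-\ep T\beta=\ep T(\beta^\sharp-\beta)+\ep\varphi[F^*]\in\ep T^{1/8}\cB$.
\end{proof}

\section{Approximate solutions of arbitrary order}\label{s.iter}

We now alternate the two constructions above in the nonlinear equation.

\begin{proposition}\label{p.approx}
For all $\Lambda,N,n$ there is $u^T\in\cM$, smooth to any prescribed order, such that for all large $T$, all $\psi\in\Psi_T$ and $T^{-\Lambda}\le\ep\le T^{-4}$,
\[
\|u^\ep_\psi-u^T\|_{C^n(\overline\Omega)}\le CT^{-N}.
\]
\end{proposition}

With $\psi=0$ and $T=\ep^{-1/5}$, this describes $u^\ep$ up to the boundary with an error smaller than any given power of $\ep$.

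\begin{proof}
Say that $u$ has a \emph{defect of order $p$} if there are $F\in\cM$, $G\in\cL$, $b\in\cB$ and $\beta\in\cB_0$ with
\begin{equation}\label{e.defect}
\left\{\begin{aligned}
&\nabla\cdot\ba^\ep(x,\nabla u)+f+f_1=T^{-p}\big(\nabla\cdot F+(\ep T)^{-1}G\big)&&\text{in }\Omega,\\
&u-g_0-\ep g=\ep T^{-p}(b+T\beta)&&\text{on }\partial\Omega .
\end{aligned}\right.
\end{equation}
Let $\Xi:=\xi_0(x,y)+DV_0$. All our approximations will satisfy $\eta:=\nabla u-\Xi\in T^{-3/8}\cM$. In the given range of $\ep$, this implies $|\eta|\le CT^{-3/8}(\log T)^C$. Taylor's formula of a sufficiently high order $j_0$ then has a negligible remainder:
\begin{equation}\label{e.taylor}
\ba^\ep(x,\Xi+\eta)=\sum_{j=0}^{j_0}\ba_j\,\eta^{\otimes j},\qquad\ba_j\in\cI+\cL .
\end{equation}
In the layer parts of the $\ba_j$ we may replace $x$ by $x'$ and $\ep$ by $0$, with an error in $T^{-1}\cL$. Thus, with $\bb$ as in (N),
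\[
\ba_0\in\ba(y,\xi_0)+\bb(DV_0)+T^{-1}\cL,\qquad\ba_1\in A+A_1+T^{-1}\cL .
\]

\emph{Step 1. Initialization.} Let $u:=\bar u+\ep\chi(y,\nabla\bar u)+\ep V_0$. By Lemma~\ref{l.calc}, $\eta\in T^{-1}\cM$. Write $\ba(y,\xi_0)=\bar\ba(\nabla\bar u)+\nabla_y\cdot\Sigma_0$ with $\Sigma_0$ smooth and skew-symmetric. Subtracting the divergence-free field $\nabla\cdot(\ep\Sigma_0)$, we find
\[
\nabla\cdot\ba(y,\xi_0)+f\in T^{-1}\nabla\cdot\cI .
\]
By \eqref{e.half} and Lemma~\ref{l.calc}(ii), the divergence of $\bb(DV_0)-T^{-1/2}F'$ belongs to $\ep^{-1}T^{-2}\cL$, and so does $f_1$. Together with the boundary condition in \eqref{e.half}, this shows that $u$ has a defect of order $\frac12$.

\emph{Step 2. Iteration.} Assume \eqref{e.defect} with $p\ge\frac12$, and write $F=F_1+F_2$ with $F_1\in\cI+\cR$ and $F_2\in\cL$. Let $w$ be given by Proposition~\ref{p.macro} for $(F_1,-\beta)$. Its trace is $\ep(-T\beta+b_1)$ with $b_1\in T^{1/8}\cB$. Let $V$ be given by case (L) of Proposition~\ref{p.half} for the data
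\[
F_2+A_1\nabla w\in T^{\frac18}\cL,\qquad G\in\cL,\qquad -b-b_1\in T^{\frac18}\cB .
\]
Set $w^*:=w+\ep V$. We have $\nabla(\ep V)\in DV+T^{-7/8}\cL$, and therefore $w^*,\nabla w^*\in T^{1/8}\cM$. The two propositions and Lemma~\ref{l.calc} give
\begin{gather*}
\nabla\cdot(\ba_1\nabla w^*+F)+(\ep T)^{-1}G\in T^{-\frac38}\big(\nabla\cdot\cM+(\ep T)^{-1}\cL\big),\\
w^*|_{\partial\Omega}+\ep(b+T\beta)\in\ep T^{-\frac38}(\cB+T\cB_0).
\end{gather*}
Replace $u$ by $u+T^{-p}w^*$. This changes $\eta$ by an element of $T^{1/8-p}\cM\subseteq T^{-3/8}\cM$. Since $\cM$ is an algebra, the terms with $j\ge2$ in \eqref{e.taylor} change by an element of
\[
T^{-\frac38}\,T^{\frac18-p}\cM=T^{-p-\frac14}\cM .
\]
The new approximation thus has a defect of order $p+\frac14$.

\emph{Step 3. The error.} Let $u^T$ be an approximation with a defect of order $p$. Strong monotonicity gives
\[
\|u^\ep_\psi-u^T\|_{H^1(\Omega)}\le C\big(T^{\Lambda+1-p}+T^{-N'}\big).
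\]
This is smaller than any given power of $1/T$, hence of $\ep$, if $p$ and $N'$ are large. In particular, the mean square of $\nabla u^\ep_\psi$ on every ball of radius $2\ep$ is bounded. By (R), $|(\ep\nabla)^i\nabla u^\ep_\psi|\le C$ for $i\le n$. The same bounds hold for $u^T$. Interpolating between $H^1$ and $C^{n+1}$, and using $\ep\ge T^{-\Lambda}$, we obtain the proposition.
\end{proof}

The next lemma will give \eqref{e.classical}. Away from the points $x_k$, an admissible function has the form $\sum_a(\log h)^aF_a(x,h)$ with $F_a$ smooth. We call it \emph{classical} if the Taylor polynomial of degree $d$ of $F_a$ at $h=0$ vanishes for $a\ge1$, and is even and independent of $\vartheta$ for $a=0$.

\begin{lemma}\label{l.classical}
If $\psi=0$, the interior part of $u^T$ is classical and equals $\bar u$ at $h=0$.
\end{lemma}

\begin{proof}
Call a resonant amplitude \emph{small} if its expansion in $\rho_k$ has no term of degree zero, for every $k$. Call an interior amplitude small if, in addition, it tends to zero as $h\to0$ away from the points $x_k$. We show by induction that $u$, $\eta$ and the data in \eqref{e.defect} are classical, and that the interior and resonant parts of $\eta$ and $F$ are small. This holds at the initial step.

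Products preserve these properties, and so do the cell and half-space operators. For $\psi=0$, the chain rule of Lemma~\ref{l.calc} involves $h$ only through $\ep$ and $r$, which are even in $h$. It also shows that $\ep\nabla-\nabla_y$ produces small amplitudes on $\cI+\cR$. It remains to examine the function $v$ of \eqref{e.v}.

In Step~2 of Proposition~\ref{p.macro}, the initial data are classical and small, thanks to the factor $Tr$ in the boundary datum. For $x'\ne x_k$ and small $h$ we have $\zeta(2\mu)=1$. All stages therefore produce classical and small amplitudes. The remainders of Step~3 are small, and vanish to high order at $h=0$ by \eqref{e.flatness}. Thus Lemma~\ref{l.green} is applied to a classical small flux and to a classical boundary datum which is $O(h^2|\log h|^C)$.

It follows that only degrees $j\ge2$ occur in \eqref{e.model}. The expansions in $\rho$ and in $h/\rho$ commute, so each homogeneous component of the data is classical and vanishes at $h=0$. By linearity, the same is true of $v^{\rm out}$. The other terms in Step~2 of Lemma~\ref{l.green} are $O(h^{d+1}|\log h|^C)$, by \eqref{e.tail} with $j\ge2$. The cutoff $\zeta(\rho/2)$ is even in $h$. Hence $v^{\rm sing}$ and the regular data in Step~3 of that lemma are classical and vanish at $h=0$. So does $v'$, whose solution operator is independent of $h$. Finally $\nabla v^{\rm sing}$ has degree at least $1$, and $\nabla v'$ is regular and vanishes at $h=0$. Both are thus small. This closes the induction, and shows that the interior part of each correction vanishes at $h=0$.
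\end{proof}

\section{Convergence of the coefficients}\label{s.limit}

Fix $m,n\in\N$ and a smooth compact subdomain $K\subseteq\Omega$. For large $T$, only the regular interior terms of $u^T$ are present on $K$. We expand them in $h=T^2\sqrt\ep$. For all $x\in K$, $y$, $\psi$, $\vartheta$ and $\ep\le T^{-4}$, we obtain
\begin{equation}\label{e.expT}
u^T=\sum_{j=0}^m\sum_{a=0}^{a_0}\ep^{\frac j2}(\log\ep)^a\,c^T_{j,a}(x,y,\vartheta,\psi)
+O\big(T^{2m+2}\ep^{\frac{m+1}2}|\log\ep|^{a_0}\big).
\end{equation}
The functions $T^{-2m-1}c^T_{j,a}$ are smooth in $(x/\ell,y)$ in the sense of Section~\ref{s.calculus}. The estimate of the remainder also holds after differentiation in these variables.

\begin{lemma}\label{l.cauchy}
Let $P\ge1$. If $\Lambda$ and $N$ are large enough, depending only on $m$ and $P$, then
\[
\big|c^{2T}_{j,a}(x,y,\vartheta,0)-c^T_{j,a}(x,y,\vartheta,0)\big|\le CT^{-P}
\]
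for all $j\le m$, $a\le a_0$, $x\in K$, $y\in\T^d$ and $\vartheta\in\T^{\cK_{2T}}$.
\end{lemma}

\begin{proof}
Fix $x\in K$ and let $S:=\{x\}\cup\{x_k:k\in\cK_{2T}\}$. Let $\mathcal E$ be the space of deformations
\[
\psi=\sum_{z\in S}e_z\,\zeta\Big(\frac{T|\cdot-z|}{4R}\Big),\qquad e_z\in\R^d,\qquad|\psi|:=\max_z|e_z| .
\]
The bumps have disjoint supports, and $\|\psi\|_T+\|\psi\|_{2T}\le CT^3|\psi|$. Hence $\psi\in\Psi_T\cap\Psi_{2T}$ if $|\psi|\le c_0T^{-3}$. On this ball, $\Delta_{j,a}:=c^{2T}_{j,a}-c^T_{j,a}$ is Lipschitz in $\psi$ with constant $CT^{2m+4}$.

We use the following observation. Given $\psi\in\mathcal E$, $\ep$, and \emph{arbitrary} $(y,\vartheta)$, there is $\psi'\in\mathcal E$ with $|\psi'-\psi|\le\sqrt d\,\ep$ for which \eqref{e.fast} produces exactly these values of $\vartheta$ and, at the point $x$, of $y$. Indeed, each of them is controlled by a different vector $e_z$.

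Define exponents by downward induction:
\[
P_m=P,\qquad Q_j=2(P_j+2m+6),\qquad P_{j-1}=P_j+mQ_j+2 .
\]
Take $N\ge P_{-1}$ and $\Lambda\ge Q_0$. We prove by induction on $j$ that
\begin{equation}\label{e.ind}
|\Delta_{j,a}(x,y,\vartheta,\psi)|\le CT^{-P_j}\qquad\text{for all }a,\ y,\ \vartheta\text{ and }|\psi|\le2^{-j-1}c_0T^{-3}.
\end{equation}
Fix such $y,\vartheta,\psi$. Let $\ep\in[T^{-Q_j},2T^{-Q_j}]$ and choose $\psi'$ as above, so that $|\psi'|\le2^{-j}c_0T^{-3}$. Both $u^T$ and $u^{2T}$ approximate $u^\ep_{\psi'}(x)$ within $CT^{-N}$. Subtract their expansions \eqref{e.expT}, use \eqref{e.ind} for the indices below $j$, and divide by $\ep^{j/2}$. Then replace $\psi'$ by $\psi$. The result is
\begin{align*}
\Big|\sum_a(\log\ep)^a\Delta_{j,a}(x,y,\vartheta,\psi)\Big|
&\le C\big(\ep^{-\frac j2}T^{-P_{j-1}}+T^{2m+2}\ep^{\frac12}+T^{2m+4}\ep\big)(\log T)^{a_0}\\
&\le CT^{-P_j-1}.
\end{align*}
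The sum on the left is a polynomial of degree at most $a_0$ in $\log\ep$. This variable ranges over an interval of length $\log2$ at distance $O(\log T)$ from the origin. The coefficients are therefore at most $CT^{-P_j-1}(\log T)^{a_0}$, which proves \eqref{e.ind}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We take $\psi=0$. Define
\[
u^T_{j,a}(x,y,\tau):=c^T_{j,a}\big(x,y,(\tau\,k\cdot x_k)_{k\in\cK_T},0\big).
\]
This function is quasiperiodic in $\tau$, with frequencies in the group described in the theorem. Its norm in $C^{2n}(K\times\T^d)$ is at most $CT^{2m+4n+1}$. Let $P'$ be given. By Lemma~\ref{l.cauchy} with $P$ large, and by interpolation,
\[
\sup_\tau\|u^{2T}_{j,a}-u^T_{j,a}\|_{C^n(K\times\T^d)}\le CT^{-P'} .
\]
Thus $u^T_{j,a}$ converges along the powers of $2$, uniformly in $\tau$ and at the rate $T^{-P'}$. The limit $u_{j,a}$ is almost periodic, with frequencies in the same group.

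Let $\varsigma:=1/(10(m+1))$. We may assume that $\Lambda\ge1+1/\varsigma$ and $N,P'\ge(m+1)/\varsigma$. Given a small $\ep$, let $T$ be a power of $2$ comparable to $\ep^{-\varsigma}$, so that $T^{2m+2}\le C\ep^{-1/5}$. Proposition~\ref{p.approx} and \eqref{e.expT} then give \eqref{e.main}, for all derivatives of order at most $n$, with right side
\begin{equation}\label{e.weak}
C\big(T^{-N}+T^{-P'}+\ep^{\frac{m+1}2-\frac15}\big)|\log\ep|^{a_0}\le C\ep^{\frac m2+\frac14}.
\end{equation}

Coefficients with this property are unique. Indeed, let $c$ be the coefficient of the dominant term in the difference of two such expansions. Then $c(x,\tau x,\tau)\to0$ as $\tau\to\infty$, uniformly on $K$. Moving $x$ by $O(1/\tau)$ and using uniform continuity, we find that $c(x,y,\tau)\to0$ for all $x$ and $y$. An almost periodic function which tends to zero vanishes, so $c=0$.

Consequently the $u_{j,a}$ do not depend on $m$, $n$, $K$ or the choices made in the construction. They are smooth on $\Omega\times\T^d$, and for each $j$ only finitely many are nonzero. Applying \eqref{e.weak} with $m+1$ in place of $m$ gives \eqref{e.main}.

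Finally, by Lemma~\ref{l.classical}, for $j\le d$ the function $u^T_{j,a}$ is independent of $\tau$ and vanishes unless $j$ is even and $a=0$. Moreover $u^T_{0,0}=\bar u$. These properties pass to the limit, and \eqref{e.classical} follows with $u_i=u_{2i,0}$.
\end{proof}

\end{document}
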